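\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lf}{\lambda_f}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,{#1})}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\KL}{\mathcal{K}\ell}
\newcommand{\sfn}{\mathsf{n}}
\newcommand{\sft}{\mathsf{t}}
\newcommand{\sfk}{\mathsf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sumstar}{\sideset{}{^\star}\sum}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
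\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\begin{document}
\title{On Hecke eigenvalues in arithmetic progressions beyond the standard level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hecke eigenvalues of a cusp form for $\SL_2(\Zz)$ cancel, with a power
saving, in a given residue class on average over all moduli $q\leq X^{1-\eta}$. This closes
the gap around $q=X^{2/3}$ with no factorisation hypothesis on $q$. In particular, twists by
Kloosterman sums cancel below the length $q^{1/2}$ for almost all primes $q$.
\end{abstract}

\maketitle

\section{Introduction}

The papers \cite{FKM,KLMS,LMS,LM} bound correlations between automorphic coefficients and
trace functions. We consider the case of $\GL_2$. Throughout, $f$ is a Hecke eigencuspform of
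level $1$, holomorphic or Maass, and $(\lf(n))_{n\geq1}$ are its Hecke eigenvalues. Given a
trace function $K$ modulo $q$ and a smooth weight $V$, one wants
\begin{equation}\label{twist}
\sum_{n\geq 1}\lf(n)K(n)V\Big(\frac nN\Big)\ll N^{1-\delta}
\end{equation}
for some $\delta>0$, with $N$ as small as possible in terms of $q$. For suitably generic $K$:
\begin{itemize}
\item Fouvry, Kowalski and Michel \cite{FKM} prove \eqref{twist} when $q$ is prime and
$N\geq q^{3/4+\eps}$.
\item Lin and Michel \cite{LM} prove it for $N\geq q^{2/3+\eps}$ when $q=q_0q_1$ is a product
of two primes with $q_0=q^{2/3+o(1)}$.
\end{itemize}

\subsubsection*{The arithmetic progression range}
A principal motivation for \eqref{twist} is the sum
$$E_V(X;q,a)=\sum_{n\equiv a\mods q}\lf(n)V\Big(\frac nX\Big).$$
Voronoi summation turns it into a sum \eqref{twist} of length $N=q^2/X$, in which
$K(n)=\Kl_2(\pm an;q)$ is a normalised Kloosterman sum. Weil's bound then gives
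$E_V(X;q,a)\ll q^{1/2+o(1)}$, which is smaller than the number of terms when
$q\leq X^{2/3-\eps}$. For the divisor function this is due to Selberg and Hooley
\cite{Hooley}.

In the language of \cite{LM}, the exponent $2/3$ is the \emph{standard level of distribution}.
To exceed it one needs \eqref{twist} for $N$ slightly below $q^{1/2}$, the \emph{a.p.\ range}.
Lin and Michel pass the corresponding range for $\GL_3\times\GL_2$ when the modulus has a
factor of the right size. Their result for $\GL_2$ stays above it.

\subsubsection*{The gap at $2/3$}
The exponent $2/3$ remains an obstacle when $a$ is fixed and one averages over $q$.
\begin{itemize}
\item Fouvry \cite{Fouvry} treats the divisor function on average over
$X^{2/3+\eps}\leq q\leq X^{1-\eps}$. For cusp forms the corresponding input is the shifted
convolution bound of Pitt \cite{Pitt}, made uniform in $a$ by Assing, Blomer and Li
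\cite{ABL}. It also requires $q\geq X^{2/3+\eps}$. This leaves a gap around $X^{2/3}$.
\item Fouvry, Iwaniec and Katz \cite{FIK} enter the gap for moduli with a prescribed
factorisation, on average over one factor. Their method extends to cusp forms.
\item Irving \cite{Irving} and Khan \cite{Khan} treat individual smooth and prime power
moduli. They use that the divisor function is a convolution.
\item Grimmelt and Merikoski \cite{GM} treat moduli with two small factors, by a method which
also applies to cusp forms. Up to logarithms they save $X^{\eps}$ for all but a proportion
$O(\sqrt\eps)$ of the moduli of size at most $X^{2/3+\eps}$.
\end{itemize}
The methods on this list that enter the gap all need $q$ to factor, so none of them applies
to prime moduli. Our main result covers every modulus.

\begin{theorem}\label{main}
Let $0<\eta\leq 1/1500$. For $X\geq 2$ and any integer $a$ with $0<|a|\leq X^{1-\eta}$,
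$$\sum_{q\leq X^{1-\eta}}\Bigg|\sum_{\substack{n\leq X,\ n\neq a\\ n\equiv a\mods q}}
\lf(n)\Bigg|\ll_{f,\eta}X^{1-\eta/31}.$$
\end{theorem}

This is an estimate of Elliott--Halberstam type for a given residue class. For each
$Q\leq \frac12X^{1-\eta}$, it shows that the inner sum is at most $(X/Q)X^{-\eta/62}$ for all
but $O(QX^{-\eta/62})$ moduli $Q<q\leq 2Q$. The exceptional set is sparse enough for the
conclusion to hold for almost all primes. Dually, the a.p.\ range can be passed for almost all
prime moduli.

\begin{corollary}\label{cortwist}
There is an absolute constant $\delta>0$ with the following property. Let $a\neq0$ be an
integer and $V\in\mathcal C_c^\infty(\Rr_{>0})$. For $Q^{1/2-\delta}\leq N\leq Q^{2/3}$,
$$\sum_{\substack{Q<q\leq 2Q\\ q\ \mathrm{prime}}}\Bigg|\sum_{n\geq1}\lf(n)\Kl_2(an;q)
V\Big(\frac nN\Big)\Bigg|\ll_{f,a,V}QN^{1-\delta}.$$
\end{corollary}

\begin{remark}
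These results do not settle the problem for an individual modulus, and the integer $a$ must be
the same for all $q$. We obtain no exponent larger than $2/3$ for a prescribed $q$. The
results are unconditional; in particular the Ramanujan--Petersson conjecture is not assumed.
\end{remark}

Theorem \ref{main} follows from two estimates for smooth sums. Let $Z\geq1$, and let $V$ be a
smooth function supported in $[1,2]$ with
\begin{equation}\label{boundV}
V^{(j)}(x)\ll_j Z^j\qquad (j\geq0).
\end{equation}
We write $q\sim Q$ for $Q<q\leq 2Q$. The first estimate covers the gap, and is the new one.

\begin{theorem}\label{gap}
Let $0<|a|\leq X/2$ and $X^{2/3-1/1000}\leq Q\leq X^{2/3+1/1000}$. Then
$$\sum_{q\sim Q}|E_V(X;q,a)|\ll Z^2X^{1-1/2000+o(1)}.$$
\end{theorem}

\begin{theorem}\label{large}
Let $0<|a|\leq X/2$ and $X^{2/3}\leq Q\leq X$. Then
$$\sum_{q\sim Q}|E_V(X;q,a)|\ll Z^7X^{o(1)}\big((XQ)^{1/2}+X^{5/4}Q^{-3/8}\big).$$
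\end{theorem}

In both bounds the implied constants depend only on $f$ and on the constants in
\eqref{boundV}. We have not optimised the exponents.

\begin{remark}
Theorem \ref{large} is essentially due to Pitt \cite{Pitt}; see also \cite[\S2.3]{ABL}, where
the underlying shifted convolution bound is stated for squarefree coefficients. We include a
short proof, without that restriction and without spectral theory.
\end{remark}

\subsubsection*{Composite auxiliary moduli}
Since $q$ need not factor, we supply the factorisation ourselves. We detect the equation
$n=a+qr$ by Jutila's circle method \cite{Jutila}, with moduli $k\approx X^{1/2}$ which are
products of four primes of chosen sizes. At $Q=X^{2/3}$, Voronoi and Poisson summation lead to
sums of the shape
$$\sum_{q\approx X^{2/3}}\alpha_q\sum_{k\approx X^{1/2}}\sum_{j\approx X^{1/6}}
e\Big(\frac{aj\bar q+q\bar j}{k}\Big),$$
in which we must save more than $X^{1/6}$. We apply the Cauchy--Schwarz inequality to $q$ and
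to a factor of $k$, and complete the sum over $q$. Weil's bound then just fails. But the
Kloosterman sums which arise have \emph{our} moduli, and $q$ has disappeared. The $q$-analogue
of van der Corput's method, applied to $j$, gives the missing power saving.

The use of factorable moduli in Jutila's method, with one factor kept outside the square,
comes from Munshi's work \cite{Munshi} on $\GL_3\times\GL_2$ shifted convolutions. For that
problem Xi \cite{Xi} combined it with the van der Corput method of Heath-Brown \cite{HB}.

\section{Proof of Theorem \ref{gap}}

\begin{notation}
We fix an arbitrarily small $\eps>0$ and write $A\lesssim B$ for $A\ll X^{C\eps}B$, with $C$
absolute. We take $X$ large. The Fourier transform is
$\widehat W(\xi)=\int W(x)e(-x\xi)\,dx$, and $\Kl_2(x;p)=p^{-1/2}S(1,x;p)$.
\end{notation}

\subsection{Standard facts}
We use the Rankin--Selberg bound and Wilton's bound (see \cite[Ch.~8]{IwSpec},
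\cite[Ch.~5]{IwTop}),
\begin{equation}\label{RS}
\sum_{n\leq x}|\lf(n)|^2\ll x,\qquad \sum_{n\leq x}\lf(n)e(n\theta)\ll x^{1/2+\eps}
\quad\text{uniformly in }\theta\in\Rr,
\end{equation}
and Weil's bound $|S(x,y;c)|\leq\tau(c)(x,y,c)^{1/2}c^{1/2}$. For $(b,k)=1$, Voronoi's formula
\cite[Thm.~A.4]{KMV} reads
\begin{equation}\label{voronoi}
\sum_{n\geq1}\lf(n)e\Big(\frac{bn}k\Big)V\Big(\frac nX\Big)
=\frac Xk\sum_{m\neq0}\lf(|m|)e\Big(-\frac{\bar bm}k\Big)\check V\Big(\frac{mX}{k^2}\Big).
\end{equation}
Here $\check V(\pm y)=\int V(x)\mathcal J_f^\pm(4\pi\sqrt{xy})\,dx$ for $y>0$, and the
$\mathcal J_f^\pm$ are Bessel kernels. These kernels are bounded, because a Maass cusp form of
level $1$ has a real non-zero spectral parameter. Under \eqref{boundV}, integration by parts
gives
\begin{equation}\label{decay}
\check V(y)\ll_A(1+|y|/Z^2)^{-A}\qquad(A\geq 0).
\end{equation}

\subsection{Short sums of Kloosterman sums}
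The final saving will come from the following lemma.

\begin{lemma}\label{vdc}
Let $p_1,p_2,p_3\leq H$ be positive integers and let $p_0>3H$ be a prime. For $i=1,2,3$ let
$g_i$ be a $p_i$-periodic function on $\Zz$ with $|g_i|\leq1$. Let
$\varphi(x)=c_1x+c_0+c_{-1}/x$, with coefficients in $\Ff_{p_0}$ and $c_{-1}\neq0$. Put
$g_0(x)=\Kl_2(\varphi(x);p_0)$ if $p_0\nmid x$, and $g_0(x)=0$ otherwise. For any interval $I$
of at most $H$ integers,
$$\sum_{j\in I}g_0(j)g_1(j)g_2(j)g_3(j)\ll
H\Big(\frac{p_1+p_2+p_3+p_0^{1/2}\log p_0}{H}\Big)^{1/8},$$
with an absolute implied constant.
\end{lemma}

\begin{proof}
Let $\Phi$ be supported on an interval of at most $H$ integers. Let $g$ be $p$-periodic with
$|g|\leq 1$ and $p\leq H$, and put $T=\lfloor H/p\rfloor$. Then
$\sum_j\Phi(j)g(j)=T^{-1}\sum_jg(j)\sum_{t=1}^T\Phi(j+pt)$, and the Cauchy--Schwarz inequality
gives
$$\Big|\frac1H\sum_j\Phi(j)g(j)\Big|^2\leq
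\frac2T\sum_{|t|<T}\Big|\frac1H\sum_j\Phi(j+pt)\ov{\Phi(j)}\Big|.$$
We apply this three times, removing the functions of periods $p_1,p_2,p_3$ in turn. By
H\"older's inequality, and as $g_0$ is real,
$$\Big|\frac1H\sum_{j\in I}g_0g_1g_2g_3(j)\Big|^8\ll\frac1{T_1T_2T_3}\sum_{|t_i|<T_i}
\frac1H\Big|\sum_{j\in I_{\mathbf t}}\prod_{\omega\in\{0,1\}^3}g_0(j+s_\omega)\Big|,$$
where $T_i=\lfloor H/p_i\rfloor$, $s_\omega=\sum_i\omega_ip_it_i$, and $I_{\mathbf t}$ is a
subinterval of $I$. Since $|g_0|\leq2$, the triples with $t_1t_2t_3=0$ contribute
$O((p_1+p_2+p_3)/H)$.

Suppose that $t_1t_2t_3\neq0$. The largest shift $s^*$ is attained by exactly one $\omega$.
Any two shifts differ by less than $3H<p_0$, so $s^*$ is incongruent to the other seven modulo
$p_0$. We claim that for every $b$,
\begin{equation}\label{complete}
\sum_{x\in\Ff_{p_0}}e\Big(\frac{bx}{p_0}\Big)\prod_\omega g_0(x+s_\omega)\ll p_0^{1/2}.
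\end{equation}
Completion then bounds the sum over $I_{\mathbf t}$ by $O(p_0^{1/2}\log p_0)$, which proves
the lemma.

The Kloosterman sheaf $\KL_2$ has trace function $-\Kl_2$. It is lisse of rank $2$ and pure of
weight $0$ on $\mathbf G_m$, tame at $0$, and totally wild with Swan conductor $1$ at $\infty$
\cite[Thm.~4.1.1]{GKM}. Let $U$ be the affine line with the zeros and poles of the eight
functions $\varphi(x+s_\omega)$ removed. Up to $O(1)$, the sum \eqref{complete} is the sum
over $U(\Ff_{p_0})$ of the trace function of
$$\mathcal G=\mathcal L_{e(bx/p_0)}\otimes\bigotimes_\omega[\varphi(x+s_\omega)]^*\KL_2.$$
Consider the point $x=-s^*$. The function $\varphi(x+s^*)$ has a simple pole there, so the
corresponding factor is totally wild. The other seven functions are regular there, so all
remaining factors are lisse or tame. Hence $\mathcal G$ is totally wild at $-s^*$, and
$H^2_c(U_{\ov\Ff_{p_0}},\mathcal G)=0$. The rank of $\mathcal G$, its number of singular
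points and its Swan conductors are absolutely bounded. By the Grothendieck--Ogg--Shafarevich
formula, so is $\dim H^1_c$. Now \eqref{complete} follows from Deligne's theorem
\cite{Deligne}.
\end{proof}

\subsection{First transformations}
The sum in Theorem \ref{gap} is trivially
$\ll\sum_{X\leq n\leq 2X}|\lf(n)|\tau(n-a)\lesssim X$. We may therefore assume
$Z\leq X^{1/4000}$. Put
$$R=\frac XQ,\qquad Y=X^{1/2000},\qquad K=X^{1/2}Y,\qquad J=\frac KR,\qquad L=JY^2.$$
Then
\begin{equation}\label{sizes}
X^{1/6-1/2000}\leq J\leq X^{1/6+3/2000},\qquad QK=XJ,\qquad KL=QY^4.
\end{equation}
The prime factors of the auxiliary moduli will have sizes
$$P_0=X^{1/4},\qquad P_1=\frac K{P_0L},\qquad P_2=X^{1/16},\qquad P_3=\frac L{P_2}.$$
Thus $P_0P_1P_2P_3=K$ and $P_2P_3=L$. By \eqref{sizes} we have
$X^{0.08}\leq P_1\leq X^{0.09}$ and $X^{0.1}\leq P_3\leq X^{0.11}$, so the four intervals
$]P_i,2P_i]$ are disjoint.

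For each $i$, divide the primes $p\sim P_i$ with $p\nmid a$ into $11$ classes, as equally as
possible. For $1\leq\nu\leq11$ let $\mcK_\nu$ be the set of products $p_0p_1p_2p_3$ in which
each $p_i\sim P_i$ belongs to the $\nu$-th class. An integer $q\sim Q$ has at most $10$ prime
factors larger than $X^{1/16}$. It is therefore coprime to every element of at least one
$\mcK_\nu$. So it suffices to fix $\mcK=\mcK_\nu$ and to bound
$$S=\sum_{q\sim Q}\alpha_qE_V(X;q,a),$$
where $|\alpha_q|\leq1$ and $\alpha_q=0$ unless $q$ is coprime to every $k\in\mcK$. Note that
$\mcK\subset\,]K,16K]$ and that
$$\Lambda:=\sum_{k\in\mcK}|(\Zz/k\Zz)^\times|\gg K^2(\log X)^{-4}.$$

Write $n=a+qr$. If $X\leq n\leq 2X$ and $q\sim Q$, then $1/4\leq r/R\leq5/2$. Fix a smooth
function $W$ supported in $[1/5,3]$ and equal to $1$ on $[1/4,5/2]$. Then
$S=\int_0^1F(\theta)G(\theta)\,d\theta$, where
$$F(\theta)=\sum_n\lf(n)V\Big(\frac nX\Big)e(n\theta),\qquad
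G(\theta)=\sum_{q\sim Q}\alpha_q\sum_rW\Big(\frac rR\Big)e(-(a+qr)\theta).$$
By \eqref{RS} and partial summation, $\|F\|_\infty\lesssim ZX^{1/2}$. By Parseval's identity
and the divisor bound, $\|G\|_2\lesssim X^{1/2}$.

Following Jutila, we define a function on $\Rr/\Zz$ by
$$\tilde I(\theta)=\frac X{2\Lambda}\sum_{k\in\mcK}\ \sumstar_{b\mods k}
\one_{\|\theta-b/k\|\leq1/X}.$$
It has mean $1$. For $t\neq0$ its $t$-th Fourier coefficient is
$$\ll\frac1\Lambda\min\Big(1,\frac X{|t|}\Big)\sum_{k\leq16K}|S(t,0;k)|
\ll\frac{K\tau(|t|)}\Lambda\min\Big(1,\frac X{|t|}\Big).$$
Hence $\|1-\tilde I\|_2\lesssim X^{1/2}/K=1/Y$. Inserting $\tilde I$ in the integral, we obtain
\begin{equation}\label{jutila}
S\lesssim \frac{ZX}Y+\max_{|\beta|\leq1/X}|S_\beta|,\qquad
S_\beta=\frac1\Lambda\sum_{k\in\mcK}\ \sumstar_{b\mods k}
F\Big(\frac bk+\beta\Big)G\Big(\frac bk+\beta\Big).
\end{equation}

We apply \eqref{voronoi} to $F(b/k+\beta)$, with the weight $V(x)e(\beta Xx)$, which still
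satisfies \eqref{boundV}. By \eqref{decay}, the dual variable may be restricted to
$0<|m|\leq M:=X^\eps Y^2Z^2$ at the cost of a negligible error. In $G$, Poisson summation gives
$$\sum_rW\Big(\frac rR\Big)e\Big(-qr\Big(\frac bk+\beta\Big)\Big)
=R\sum_{j\equiv qb\mods k}\widehat W\Big(\frac{jR}k+qR\beta\Big).$$
Since $|qR\beta|\leq2$, we may restrict to $|j|\leq J_1:=X^\eps J$. As $(q,k)=1$, summing over
$b$ amounts to summing over all $j$ coprime to $k$, with $b\equiv j\bar q\mods k$.

We estimate the sum over $m$ trivially, using $\sum_{m\leq M}|\lf(m)|\ll M$. Since
$XRM/K^3=X^\eps Z^2/J$, we get
\begin{equation}\label{Sbeta}
S_\beta\lesssim1+\frac{Z^2}J|\Sigma|,
\end{equation}
where, for some $0<|m|\leq M$ and some coefficients $|w_k|\leq1$,
$$\Sigma=\sum_{q\sim Q}\alpha_q\sum_{\substack{k\in\mcK\\ (k,q)=1}}w_k
\sum_{\substack{|j|\leq J_1\\ (j,k)=1}}\widehat W\Big(\frac{jR}k+qR\beta\Big)
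e\Big(-\frac{aj\bar q+mq\bar j}k\Big).$$

\subsection{Cauchy--Schwarz}
Write $k=k_0\ell$, with $k_0=p_0p_1\asymp K/L$ and $\ell=p_2p_3\asymp L$. Fix a smooth
function $U\geq\one_{[1,2]}$ supported in $[1/2,3]$. The Cauchy--Schwarz inequality in the
variables $(q,k_0)$ gives
\begin{equation}\label{CS}
|\Sigma|^2\ll\frac{QK}L\sum_{k_0}\sum_{\ell,\ell'}|T(k_0\ell,k_0\ell')|,
\end{equation}
where
$$T(k,k')=\sum_{j,j'}\sum_{(q,kk')=1}\Omega_{j,j'}\Big(\frac qQ\Big)
e\Big(-\frac{aj\bar q+mq\bar j}k+\frac{aj'\bar q+mq\ov{j'}}{k'}\Big)$$
and
$$\Omega_{j,j'}(x)=U(x)\,\widehat W\Big(\frac{jR}k+xX\beta\Big)\,
\ov{\widehat W\Big(\frac{j'R}{k'}+xX\beta\Big)}.$$
Here and below, $|j|,|j'|\leq J_1$ and $(j,k)=(j',k')=1$.

Put $d=(k,k')$, $u=k/d$, $u'=k'/d$ and $c=duu'$. The integer $c$ is squarefree, is coprime to
$a$, and has at most six prime factors. Moreover $k_0\mid d$ and $u\asymp u'\ll L$. The
exponential in $T(k,k')$ equals $e(-(aA\bar q+Bq)/c)$, where
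$$A=ju'-j'u,\qquad B=m(\bar ju'-\ov{j'}u),$$
the inverses of $j$ and $j'$ being taken modulo $k$ and $k'$ respectively. By Poisson
summation in $q$,
$$T(k,k')=\frac Qc\sum_{h\in\Zz}\sum_{j,j'}\widehat\Omega_{j,j'}\Big(\frac{hQ}c\Big)
S(aA,B-h;c).$$
Regarding $j$ as a real variable, we have $\widehat\Omega_{j,j'}(\xi)\ll(1+|\xi|)^{-2}$ and
$\partial_j\widehat\Omega_{j,j'}(\xi)\ll J^{-1}(1+|\xi|)^{-2}$. Partial summation in $j$
therefore gives
\begin{equation}\label{Tbound}
T(k,k')\lesssim\Big(1+\frac Qc\Big)\max_h\sum_{j'}\max_I
\Big|\sum_{\substack{j\in I\\ (j,k)=1}}S(aA,B-h;c)\Big|,
\end{equation}
where $I$ runs over the subintervals of $[-J_1,J_1]$.

For a prime $p$ we have $S(x,y;p)=p^{1/2}\Kl_2(xy;p)$ unless $p$ divides both $x$ and $y$.
Since $(j,k)=(j',k')=1$, the integer $A$ is coprime to $uu'$. Twisted multiplicativity and
Weil's bound now yield
\begin{equation}\label{split}
S(aA,B-h;c)=c^{1/2}\prod_{p\mid c}\Kl_2(\varphi_p(j);p)
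+O\big(c^{1/2}(A,d)^{1/2}\one_{(A,d)>1}\big),
\end{equation}
where $\varphi_p(j)\equiv a\,\ov{(c/p)}^{\,2}A(B-h)\mods p$.

\subsection{Contribution of the generic terms}
Fix $h$ and $j'$, and consider the product in \eqref{split} as a function of $j$. If
$p\mid u'$, then $\varphi_p(j)$ does not depend on $j$. If $p\mid k$, it depends only on $j$
modulo $p$. For $p=p_0$ it is the rational function
$$\varphi_{p_0}(j)=a\,\ov{(c/p_0)}^{\,2}\,(u'j-uj')\Big(\frac{mu'}j-mu\ov{j'}-h\Big).$$
The coefficient of $1/j$ is $-a\,\ov{(c/p_0)}^{\,2}muu'j'$. It is non-zero in $\Ff_{p_0}$,
because $p_0\nmid auu'j'$ and $0<|m|\leq M<p_0$.

We can thus apply Lemma \ref{vdc} with $H=2J_1+1$, absorbing the condition $(j,k)=1$ into the
functions $g_i$. Its size conditions hold by \eqref{sizes}. We have
$p_1+p_2+p_3+p_0^{1/2}\ll X^{1/8}$ and
$$(X^{1/8}/J)^{1/8}\leq X^{-(1/24-1/2000)/8}\leq X^{-1/200}.$$
Hence
\begin{equation}\label{generic}
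\sum_{j'}\max_I\Big|\sum_{\substack{j\in I\\ (j,k)=1}}\prod_{p\mid c}\Kl_2(\varphi_p(j);p)\Big|
\lesssim J^2X^{-1/200}.
\end{equation}

\subsection{Contribution of the degenerate terms}
We turn to the error term in \eqref{split}.

Suppose first that $A=0$. Then $u\mid j$ and $u'\mid j'$, so $u=u'=1$. This means that $k=k'$
and $j=j'$. Since $c=k\leq Q$, these terms contribute $\lesssim QJ$ to \eqref{Tbound}.

Suppose next that $A\neq0$. We have $|A|\ll J_1u$. A value of $A$ determines $j$ modulo $u$,
and $A$ and $j$ together determine $j'$. So, for $e\mid d$, the number of pairs $(j,j')$ with
$A\neq0$ and $e\mid A$ is
$$\ll\frac{J_1u}e\Big(\frac{J_1}u+1\Big)\lesssim\frac{J^2Y^2}e,$$
because $u\ll L=JY^2$. Every divisor $e>1$ of $d$ exceeds $X^{1/16}$. Therefore
$$\sum_{\substack{j,j'\\ A\neq0}}(A,d)^{1/2}\one_{(A,d)>1}\lesssim J^2Y^2X^{-1/32}
\leq J^2X^{-1/200}.$$
Combining these two cases with \eqref{Tbound}--\eqref{generic}, we have shown that
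\begin{equation}\label{Tfinal}
T(k,k')\lesssim QJ\,\one_{k=k'}+\big(c^{1/2}+Qc^{-1/2}\big)J^2X^{-1/200}.
\end{equation}

\subsection{Bounding $S$: conclusion}
Fix $k_0$. We have $c=ku'\asymp Ku'$, and the pair $(\ell,u')$ determines $\ell'$ in at most
four ways. Using $KL=QY^4$, we find
$$\sum_{\ell,\ell'}\big(c^{1/2}+Qc^{-1/2}\big)\ll L^2(KL)^{1/2}+QK^{-1/2}L^{3/2}
\ll L^2Q^{1/2}Y^2.$$
Inserting \eqref{Tfinal} into \eqref{CS} gives
$$\frac{|\Sigma|^2}{J^2}\lesssim\frac{QK^2}{L^2J^2}\big(LQJ+L^2Q^{1/2}Y^2J^2X^{-1/200}\big)
=\frac{X^2}{Y^2}+Q^{3/2}XY^4X^{-1/200}.$$
The last term is at most $X^{2+3/2000+4/2000-10/2000}\leq X^2/Y^2$. By \eqref{Sbeta} and
\eqref{jutila} we conclude that $S\lesssim Z^2X/Y$. This proves Theorem \ref{gap}.

\section{Proof of Theorem \ref{large}}

\subsection{First transformations}
Let $R=X/Q$ and let $U$ be as above. Writing $n=a+qr$ and applying the Cauchy--Schwarz
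inequality, we get
\begin{equation}\label{CS2}
\Big(\sum_{q\sim Q}|E_V(X;q,a)|\Big)^2\ll Q\sum_{R/6\leq r,r'\leq5R}|D(r,r')|,
\end{equation}
where
$$D(r,r')=\sum_qU\Big(\frac qQ\Big)\lf(a+qr)\lf(a+qr')V\Big(\frac{a+qr}X\Big)
\ov{V\Big(\frac{a+qr'}X\Big)}.$$
The terms $r=r'$ sum to $\ll\sum_{X\leq n\leq 2X}|\lf(n)|^2\tau(n-a)\lesssim X$.

Let $r\neq r'$. Put $v=(r,r')$, $r=vs$, $r'=vs'$ and $h=a(s'-s)\neq0$, and choose integers
with $\mu s+\mu's'=1$. The solutions of $s'n-sn'=h$ are $n=a+sz$, $n'=a+s'z$ with $z\in\Zz$,
and $z=\mu(n-a)+\mu'(n'-a)$. The sum $D(r,r')$ runs over the solutions with $v\mid z$.
Detecting this condition by additive characters, we obtain $|D(r,r')|\leq\max_t|D_t|$, where
$$D_t=\sum_{s'n-sn'=h}\lf(n)\lf(n')V_1\Big(\frac nX\Big)\ov{V\Big(\frac{n'}X\Big)}
e\Big(\frac{t\mu n+t\mu'n'}v\Big).$$
The weight $V_1(x)=V(x)U((xX-a)/(rQ))$ satisfies \eqref{boundV}.

\subsection{Fourier coefficients along a horocycle}
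Let $G=\mathrm{PGL}_2^+(\Rr)$, and write
$\sfn(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and
$\sft(y)=\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$. For a smooth function
$\phi$ on $G$, let $\|\phi\|_{(3)}$ be the sum of the sup norms of its derivatives of order at
most $3$, taken along a fixed basis of left-invariant vector fields. As in the work of Blomer
and Harcos \cite{BH}, we realise the weights by vectors in the representation generated
by $f$.

\begin{lemma}\label{kirillov}
Let $V_0$ be supported in $[1/60,60]$ and satisfy \eqref{boundV}. There is a smooth function
$\phi$ on $\SL_2(\Zz)\backslash G$ with $\|\phi\|_{(3)}\ll Z^7$ and
$$\phi(\sfn(x)\sft(y))=\sum_{n\geq1}\frac{\lf(n)}{n^{1/2}}V_0(ny)e(nx).$$
\end{lemma}

\begin{proof}
The usual lift $\phi_0$ of $f$ to $G$ is bounded, as are all its derivatives, and
$$\phi_0(\sfn(x)\sft(y))=\sum_{n\neq0}\frac{\lf(|n|)}{|n|^{1/2}}W_f(ny)e(nx).$$
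For $y>0$, the function $W_f(y)$ is a multiple of $y^{\kappa/2}e^{-2\pi y}$ if $f$ is
holomorphic of weight $\kappa$, and of $y^{1/2}K_{it_f}(2\pi y)$ if $f$ has spectral parameter
$t_f$. It has no large zeros. After translating $\phi_0$ on the right by a fixed $\sft(y_0)$,
we may assume that $W_f$ does not vanish on $[1/60,\infty[$.

Put $\psi=V_0/W_f$ and $\phi(g)=\int\widehat\psi(\xi)\phi_0(g\sfn(\xi))\,d\xi$. Since
$\sft(y)\sfn(\xi)=\sfn(y\xi)\sft(y)$, the $n$-th term of the expansion is multiplied by
$\psi(ny)$, which gives the formula. The entries of $\mathrm{Ad}(\sfn(\xi))$ are
$O((1+|\xi|)^2)$, so $\|\phi\|_{(3)}\ll\int|\widehat\psi(\xi)|(1+|\xi|)^6\,d\xi\ll Z^7$.
\end{proof}

For $v\mid N$, let $\Gamma(N,v)$ be the group of matrices in $\Gamma_0(N)$ whose lower right
entry is congruent to $\pm1$ modulo $v$. Its index in $\SL_2(\Zz)$ is $O(N^{1+\eps}v)$.

\begin{lemma}\label{horocycle}
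Let $\Phi$ be a smooth function on $\Gamma(N,v)\backslash G$, let $h\neq0$ be an integer, and
put $\Psi(g)=\int_0^1\Phi(\sfn(x)g)e(-hx)\,dx$. For $0<y\leq1$,
$$|\Psi(\sft(y))|^2\ll(N|h|/y)^{\eps}\,\|\Phi\|_{(3)}^2\,\big(Nvy+v(h,N)^{1/2}y^{1/2}\big).$$
\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma(N,v)$, and use the coordinates $g=\sfn(x)\sft(w)\sfk$ with
$\sfk\in\SO_2(\Rr)$, in which $dg=w^{-2}dx\,dw\,d\sfk$. If $\mcD$ is a left-invariant
differential operator, then $\mcD\Psi$ is the $h$-th Fourier coefficient of $\mcD\Phi$, and
$|\mcD\Psi|$ is left invariant under the $\sfn(x)$. The Sobolev inequality near the identity
of $G$ bounds $|\Psi(\sft(y))|$ by a sum of $O(1)$ terms
$$y\int_{y/2}^{2y}\int_{\SO_2(\Rr)}|\mcD\Psi(\sft(w)\sfk)|\,d\sfk\,\frac{dw}{w^2},$$
with $\mcD$ of order at most $3$. Fix such a $\mcD$. For $y/2\leq w\leq2y$ let
$\omega(w,\sfk)$ be the complex sign of $\mcD\Psi(\sft(w)\sfk)$, and let $\omega=0$ for other
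$w$. Put
$$\vartheta(g)=e(hx)\omega(w,\sfk),\qquad
P(g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\vartheta(\gamma g).$$
By unfolding, the term above equals $y\langle\mcD\Phi,P\rangle$. Thus it is at most
\begin{equation}\label{poincare}
y\,\|\Phi\|_{(3)}\vol(\Gamma\backslash G)^{1/2}\|P\|_2.
\end{equation}

Let $\sigma_c=\left(\begin{smallmatrix}0&-1/c\\c&0\end{smallmatrix}\right)$. Unfolding again
and using the double coset decomposition of $\Gamma$,
$$\|P\|_2^2=O\Big(\frac1y\Big)+\sum_{\substack{c\geq1\\ N\mid c}}\
\sumstar_{\substack{b\mods c\\ b\equiv\pm1\mods v}}e\Big(\frac{h(b+\bar b)}c\Big)
\int_G\vartheta(\sigma_cg)\ov{\vartheta(g)}\,dg.$$
The integrand vanishes unless $y/2\leq w\leq2y$ and $w/(c^2(x^2+w^2))\geq y/2$. These
conditions force $|x|\leq2/c$ and $c\leq4/y$, so the integral is $O(1/(cy))$. Detecting the
condition $b\equiv\pm1\mods v$ by additive characters expresses the sum over $b$ in terms of
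the sums $S(h+tc/v,h;c)$. By Weil's bound it is $O(\tau(c)(h,c)^{1/2}c^{1/2})$. Hence
$$\|P\|_2^2\ll\frac1y\Big(1+\sum_{\substack{c\leq4/y\\ N\mid c}}
\frac{\tau(c)(h,c)^{1/2}}{c^{1/2}}\Big)
\ll\frac{(|h|/y)^\eps}y\Big(1+\frac{(h,N)^{1/2}}{Ny^{1/2}}\Big).$$
Inserting this into \eqref{poincare} proves the lemma.
\end{proof}

\subsection{Bounding $D(r,r')$: conclusion}
Let $\rho=s/s'\in[1/30,30]$. Let $\phi_1$ and $\phi_2$ be given by Lemma \ref{kirillov} for
the weights $x^{1/2}V_1(x)$ and $(x/\rho)^{1/2}V(x/\rho)$, and put
$$\Phi(g)=\phi_1\big(\sfn(t\mu/v)\sft(s')g\big)\,\ov{\phi_2\big(\sfn(-t\mu'/v)\sft(s)g\big)}.$$
Then $\|\Phi\|_{(3)}\ll Z^{14}$, and comparing Fourier expansions shows that
$$D_t=X\Psi(\sft(y)),\qquad y=\frac1{s'X}\asymp\frac v{RX}.$$

The function $\Phi$ is left invariant under $\Gamma(rr',v)$. Indeed $rr'=v^2ss'$, so
conjugating an element of this group by $\sft(s)$ or $\sft(s')$ gives an integral matrix whose
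lower left entry is divisible by $v^2$ and whose diagonal entries are congruent modulo $v$.
Such a matrix stays integral after conjugation by any $\sfn(b/v)$ with $b\in\Zz$. Lemma
\ref{horocycle} now gives
$$D(r,r')\lesssim Z^{14}X\Big(\frac v{Q^{1/2}}+\frac{v^{3/4}(h,rr')^{1/4}}{R^{1/2}Q^{1/4}}\Big).$$

We sum this over $r\neq r'$. First, $\sum_{r,r'}v\lesssim R^2$. Next, since $(s'-s,ss')=1$,
$$(h,rr')\leq(a,v)^2(a,s)(a,s')(s'-s,v^2).$$
For $b\neq0$ we have $\sum_{1\leq s\leq x}(b,s)\leq\tau(|b|)x$. H\"older's inequality in
$(s,s')$ therefore yields
$$\sum_{r\neq r'}v^{3/4}(h,rr')^{1/4}\lesssim\sum_vv^{3/4}(a,v)^{1/2}\frac{R^2}{v^2}
\lesssim R^2.$$
So the right-hand side of \eqref{CS2} is
$$\lesssim QX+Z^{14}X^2\Big(\Big(\frac{R^2}Q\Big)^{1/2}+\Big(\frac{R^2}Q\Big)^{1/4}\Big).$$
As $R^2/Q=X^2/Q^3\leq1$, Theorem \ref{large} follows.

\section{Proof of Theorem \ref{main}}

For small moduli, additive characters and \eqref{voronoi} give
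$$E_V(X;q,a)=\frac1q\sum_{c\mid q}\frac Xc\sum_{m\neq0}\lf(|m|)S(a,m;c)
\check V\Big(\frac{mX}{c^2}\Big).$$
By \eqref{RS} and the Cauchy--Schwarz inequality,
$\sum_{m\leq x}|\lf(m)|(m,c)^{1/2}\ll\tau(c)x$. Weil's bound and \eqref{decay} then show that
$E_V(X;q,a)\ll Z^2q^{1/2+\eps}$.

We use this for $Q<X^{2/3-1/1000}$, Theorem \ref{large} for $Q>X^{2/3+1/1000}$, and Theorem
\ref{gap} in between. For all $Q\leq X$ and $0<|a|\leq X/2$ we obtain
\begin{equation}\label{smooth}
\sum_{q\sim Q}|E_V(X;q,a)|\lesssim Z^7\big(X^{1-1/3000}+(XQ)^{1/2}\big).
\end{equation}

It remains to remove the smoothing. Take $Z=X^{\eta/15}$. Let $V$ be supported in $[1,2]$,
equal to $1$ on $[1+1/Z,2-1/Z]$, and satisfy $0\leq V\leq1$ and \eqref{boundV}. Let $X'$ run
over the numbers $2^{-i}X$ with $i\geq1$ and $X'\geq X/Z$. On the positive integers,
$\sum_{X'}V(n/X')$ agrees with $\one_{n\leq X}$ outside a set $\mathcal N\subset[1,X]$ of
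$O(X/Z)$ elements. This set contributes at most
$$\sum_{n\in\mathcal N,\ n\neq a}|\lf(n)|\tau(|n-a|)\lesssim X^{1/2}|\mathcal N|^{1/2}
\ll X^{1-\eta/30}.$$
Each $X'$ satisfies $X^{1-\eta}\leq X'/2$, so \eqref{smooth} applies with $X'$ in place of $X$
to every dyadic range of moduli up to $X^{1-\eta}$. Since $\eta\leq1/1500$, the smooth sums
contribute $\lesssim Z^7X^{1-\eta/2}=X^{1-\eta/30}$. Taking $\eps$ small enough in terms of
$\eta$ proves Theorem \ref{main}.

\section{Proof of Corollary \ref{cortwist}}

We may assume that $Q>|a|$. Put $X=Q^2/N\geq Q^{4/3}$. Opening the Kloosterman sum and
applying \eqref{voronoi}, we have for prime $q\sim Q$
$$\sum_n\lf(n)\Kl_2(an;q)V\Big(\frac nN\Big)=\frac N{q^{1/2}}\sum_{m\neq0}\lf(|m|)
\Big(\one_{m\equiv a\mods q}-\frac1q\Big)\check V\Big(\frac{mN}{q^2}\Big).$$
The function $y\check V'(y)$ is the transform of $-(xV(x))'$, so it is $O((1+|y|)^{-2})$. By
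partial summation, the sum in the corollary is
$$\ll\frac N{Q^{1/2}}\int_1^\infty\sum_\pm\sum_{q\sim Q}
\Big|\sum_{m\leq t}\lf(m)\Big(\one_{m\equiv\pm a\mods q}-\frac1q\Big)\Big|
\Big(1+\frac tX\Big)^{-2}\frac{dt}t.$$

In the sum over $q$, the terms with $1/q$ contribute $O(t^{1/2+\eps})$ by \eqref{RS}, and the
term $m=\pm a$ contributes $O(Q)$. The remaining terms contribute $O(t^{1+\eps})$ trivially.
For $t\geq Q^{5/4}$ they contribute $O(t^{1-\delta_0})$, with $\delta_0=1/46500$, by Theorem
\ref{main} with $\eta=1/1500$. Since $Q^{5/4}\leq X^{15/16}$, the total is
$$\ll NQ^{-1/2}X^{1-\delta_0}\leq Q^{3/2-\delta_0}.$$
With $\delta=\delta_0/2$, this is at most $QN^{1-\delta}$ whenever $N\geq Q^{1/2-\delta}$.

\end{document}
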